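\documentclass[10pt]{amsart}
\usepackage{amssymb,mathtools,lmodern}
\newcommand{\Int}{\operatorname{int}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H^3}
\newcommand{\F}{\mathcal F}
\newcommand{\PP}{\mathcal P}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{con}[thm]{Conjecture}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{notation}[thm]{Notation}
\newtheorem{remark}[thm]{Remark}

\begin{document}

\title{Taut foliations from cusped tori in finite covers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Suppose $M$ is a closed, oriented, hyperbolic 3-manifold, and suppose $\xi$ is a co-oriented plane field on $M$. We show that the pullback of $\xi$ to some finite cover is homotopic to a smooth taut foliation if and only if the Euler class of $\xi$ has dual Thurston norm at most one. The Haefliger class of the foliation can be prescribed at the same time. Thus Thurston's inequality is the only obstruction to a virtual $h$-principle for taut foliations of hyperbolic 3-manifolds; in particular, neither the Hopf invariant nor the Godbillon--Vey number gives one. The proof uses a branched surface whose complement includes solid tori with six cusps, each of which can be foliated in three ways. As an application, we determine which plane fields on $M$ are virtually homotopic to tight contact structures.
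\end{abstract}

\maketitle

\section{Introduction}

Foliations of closed 3-manifolds are plentiful, while taut foliations are scarce. We begin by recalling how much of this difference can be seen by homotopy theory. Throughout, 3-manifolds are oriented and their finite covers are connected. Plane fields, foliations, and Haefliger structures are co-oriented, of codimension one, and of class $C^\infty$.

A foliation $\F$ of a closed 3-manifold $M$ determines a plane field $T\F$ and a Haefliger structure. By Thurston's existence theorem \cite{Th76}, every pair $(\xi,\mathcal H)$ consisting of a plane field and a Haefliger structure arises in this way, up to homotopy. Recall that $\F$ is \emph{taut} if every leaf meets a closed transversal.

\begin{definition}
Let $x$ denote the Thurston norm on $H_2(M;\R)$. The \emph{dual norm} $x^*(a)$ of $a\in H^2(M;\R)$ is the least $t\ge 0$ such that $|\langle a,u\rangle|\le t\,x(u)$ for all $u$.
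\end{definition}

The Euler class of a taut foliation of a hyperbolic manifold satisfies Thurston's inequality $x^*(e(\F))\le 1$ \cite{Th86}. Moreover, Kronheimer and Mrowka \cite{KrM} proved that only finitely many homotopy classes of plane fields contain taut foliations. Which classes these are is a long-standing problem, even at the level of the Euler class. Gabai realized the vertices of the dual unit ball (see \cite{GY}), and Thurston conjectured that every even integral class of norm one is realized. This was disproved by Yazdi and Gabai--Yazdi \cite{Ya,GY}, and Liu \cite{Liu1} found counterexamples covering every closed hyperbolic 3-manifold. Attention has therefore turned to the virtual form of the problem.

\begin{con}[Virtual Euler class one conjecture \cite{Ya,Liu2}]\label{yazdi}
Let $M$ be closed and hyperbolic. Every even integral class in $H^2(M;\R)$ of dual norm one pulls back, on some finite cover, to the real Euler class of a taut foliation.
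\end{con}

Liu \cite{Liu2} proved this when a certain Alexander polynomial is nonzero. Xie \cite{Xie} proved the analogous statement, for all rational classes of norm at most one, on closed aspherical graph manifolds.

These results concern the real Euler class, which is only the first of three invariants of $(\xi,\mathcal H)$ that survive in all finite covers. When $e(\xi)$ is torsion, the plane fields that agree with $\xi$ off a ball are distinguished by an integer, the \emph{Hopf invariant}. The Haefliger structure has a class in $H_3(B\overline\Gamma_1;\Z)$, which determines the Godbillon--Vey number. Each of these is multiplied by the degree of a cover. Since only finitely many Hopf invariants occur for taut foliations of any one manifold, one might expect a bound linear in the volume, and such a bound would be a second virtual obstruction. To state the full problem, we introduce:

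\begin{definition}
A pair $(\xi,\mathcal H)$ on $M$ is \emph{virtually taut} if some finite cover $p\colon\widehat M\to M$ has a taut foliation $\F$ such that $T\F$ is homotopic to $p^*\xi$ and $\F$ is homotopic to $p^*\mathcal H$ as a Haefliger structure.
\end{definition}

\begin{question}\label{question}
Which pairs $(\xi,\mathcal H)$ are virtually taut?
\end{question}

In this paper we answer Question~\ref{question} for closed hyperbolic manifolds. Section~\ref{groups} contains the results we need about Kleinian groups, and Section~\ref{sutured} those about sutured manifolds. In Section~\ref{persistent} we build a branched surface across which every suitable foliation of the complement extends. Its complement includes solid tori that we call \emph{switches}. In Section~\ref{modify} we use the rest of the complement to adjust the Euler class. In Section~\ref{application} we show that resetting $4m$ switches can change the Hopf invariant by about $2m^2$, and we deduce the following.

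\medskip

\noindent\textbf{Theorem \ref{main}.} \emph{Let $M$ be a closed hyperbolic 3-manifold. A pair $(\xi,\mathcal H)$ on $M$ is virtually taut if and only if $x^*(e(\xi))\le 1$.}

\medskip

Every even integral class is the Euler class of a plane field, so the theorem contains the assertion of Conjecture~\ref{yazdi}. On a hyperbolic rational homology sphere, including one with no taut foliation of its own, it says that \emph{every} pair is virtually taut. We obtain no bound on the degree of the cover. We end with two consequences.

\medskip

\noindent\textbf{Corollary \ref{final}.} \emph{Let $M$ be a closed hyperbolic 3-manifold.}
\begin{enumerate}
\item \emph{Given a trivialization of $TM$, an integer $d$, and a real number $t$, there is a finite cover, of some degree $n$, with a taut foliation that has Euler class zero, Hopf invariant $nd$, and Godbillon--Vey number $nt$.}
\item \emph{A plane field $\xi$ on $M$ is virtually homotopic to a tight contact structure if and only if $x^*(e(\xi))\le 1$. The contact structure can be chosen universally tight and of either sign.}
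\end{enumerate}

\section{Acknowledgement of sources}

Our starting point is the construction of Delman and Roberts \cite{DR}. They let a Seifert surface branch into a torus surrounding the knot, and they choose the co-orientations of the sectors so that cusps appear inside the torus while the outside remains a taut sutured manifold. The resulting lamination persists however the cusped region is filled. They use this freedom to vary a surgery slope. We use it, with longitudinal cusps, to vary a homotopy class.

Assigning different foliations to different lifts of one region is the idea of Liu's medley construction \cite{Liu2}. Proposition~\ref{face} is a relative form of Gabai's argument for vertices; compare the results of Juh\'asz \cite{Ju} and Agol--Zhang \cite{AZ}. Immersed $\pi_1$-injective 2-complexes were used by Sun \cite{Sun} to prescribe torsion in finite covers. The last step in the proof of Theorem~\ref{main} is a direct application of Mather's theorem \cite{Ma}.

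\section{Surface subgroups and books}\label{groups}

\begin{notation}
From now on $M=\HH/G$ is closed. For $H\le G$, we write $M_H=\HH/H$, and $\Lambda(H)$ and $\Omega(H)$ denote the limit set and the domain of discontinuity. A \emph{quasi-Fuchsian} group is a convex cocompact group isomorphic to the fundamental group of a closed orientable surface of genus at least two. We write $X|_A$ for $X$ cut open along $A$. For a compact surface, $\chi_-$ is the sum of $\max(0,-\chi)$ over its components.
\end{notation}

We use the following known results.

\begin{thm}\label{facts}
\begin{enumerate}
\item A finitely generated subgroup of infinite index in $G$ is convex cocompact or a virtual fiber group \cite{Ag1,CG,Ca}.
\item $M$ virtually fibers, finitely generated subgroups of $G$ are separable, and convex cocompact subgroups are virtual retracts \cite{Ag2,HW}. Hence, for $H$ finitely generated, any compact subset of $M_H$ embeds in an intermediate finite cover of $M$ \cite{Sc}.
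\item A product of finitely many convex cocompact subgroups is closed in the profinite topology of $G$ \cite{Mi}.
\item Any two disjoint round circles in $\partial\HH$ are separated by the limit set of a quasi-Fuchsian subgroup of $G$ \cite{KaM,CF}.
\item If $H,K\le G$ are convex cocompact, then $\Lambda(H\cap K)=\Lambda(H)\cap\Lambda(K)$ \cite{SS}.
\end{enumerate}
\end{thm}

Our first lemma traps a surface between two chains of surfaces.

\begin{lemma}\label{trap}
Let $H\le G$ be a nontrivial finitely generated free group. Let $\Theta_0$ and $\Theta_1$ be disjoint, closed, connected, nonempty, $H$-invariant subsets of $\Omega(H)$ with compact quotients. Then $H$ lies in a quasi-Fuchsian group $J\le G$ with $\Lambda(J)\cap\Theta_0=\emptyset$.
\end{lemma}

\begin{proof}
Choose disjoint $H$-invariant neighborhoods $O_i\subset\Omega(H)$ of the sets $\Theta_i$. By Theorem~\ref{facts}(4), each point of $\Theta_i$ lies in an open Jordan disk $D$ that is bounded by the limit set of a quasi-Fuchsian group $K_D$ and is contained in a closed round disk in $O_i$. Finitely many such disks and their $H$-translates cover $\Theta_i$; set $K_{hD}=hK_Dh^{-1}$. The family is locally finite, so we may discard every disk that is properly contained in another. Call the remaining family $\mathcal U_i$.

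The graph whose vertices are the disks of $\mathcal U_i$, and whose edges are the intersecting pairs, is connected, and $H$ acts on it freely with finite quotient. Adjacent disks are not nested and do not cover the sphere, so their boundaries meet. Thus $K_D\cap K_{D'}$ is infinite for each edge.

Let $C_D\subset\HH$ be the convex hull of $\partial D$. Hulls from different families lie in disjoint half-spaces. For orbit representatives $D\in\mathcal U_0$ and $D'\in\mathcal U_1$, the elements $g\in G$ with $C_D\cap gC_{D'}\ne\emptyset$ form finitely many double cosets $K_DgK_{D'}$, none of which meets $H$. By Theorem~\ref{facts}(3), some normal subgroup $G'$ of finite index misses all the sets $HK_DgK_{D'}$. Put $G_1=HG'$. In $M_{G_1}$ the two families of hulls then have disjoint compact images $X_0$ and $X_1$.

Form a graph of spaces with one vertex space $C_D/(K_D\cap G_1)$ for each orbit in $\mathcal U_i$. For each orbit of edges, attach an annulus joining the two copies of the closed geodesic of a nontrivial element of $K_D\cap K_{D'}\cap G_1$. This space maps to $X_i$. Its fundamental group $A_i$ maps onto the subgroup $L_i\le G_1$ generated by $H$ and the groups $K_D\cap G_1$, $D\in\mathcal U_i$. We observe:

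\smallskip
$(*)$ \emph{If $A_i\to G_1$ factors through a group acting on a tree with trivial edge stabilizers, then $A_i$ fixes a vertex.}
\smallskip

\noindent Indeed, each conjugate of a vertex group is a closed surface group that injects, so it fixes a unique vertex. Adjacent ones share an element with nontrivial image, so they fix the same vertex. This vertex is then fixed by $A_i$.

Choose a closed surface splitting $M_{G_1}$ into submanifolds $V_0\supset X_0$ and $V_1\supset X_1$. Up to conjugacy, $A_i\to G_1$ factors through the fundamental group of a component of $V_i$. By $(*)$, this remains true when the surface is compressed. It also remains true when a ball bounded by a sphere component is absorbed into the region outside it. We may therefore assume that the surface is incompressible, with no sphere components. In the dual tree, $L_0$ fixes a vertex coming from $V_0$, and $L_1$ fixes one coming from $V_1$. Hence $H$ fixes an edge. Let $J$ be its stabilizer. If $J$ were a virtual fiber group, every vertex group would be one too, and could not contain a quasi-Fuchsian group. So $J$ is quasi-Fuchsian.

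Finally, let $D\in\mathcal U_0$. Since $K_D\cap G_1$ fixes a vertex, $\partial D$ lies in the closure of one component of $\Omega(J)$. The other component misses $\partial D$ and accumulates on $\Lambda(H)$, so it lies outside $D$. Its frontier $\Lambda(J)$ therefore misses $D$.
\end{proof}

\begin{cor}\label{subsurface}
Let $H\le G$ be a nontrivial finitely generated free group, and let $P$ be a compact orientable surface with $\pi_1P\cong H$. Some finite cover $M_1$ of $M$ retracts onto an embedded closed orientable surface $Y$ that contains a copy of $P$ with fundamental group $H$.
\end{cor}

\begin{proof}
The manifold $(\HH\cup\Omega(H))/H$ is a handlebody, which we identify with $P\times[0,1]$. Apply Lemma~\ref{trap} with $\Theta_i$ the preimage of $P\times\{i\}$. Then $\Theta_0$ lies in a component $\Delta$ of $\Omega(J)$, so $P$ embeds in $\Delta/H$. By separability it embeds in a finite cover $Y$ of $\Delta/J$. Now apply Theorem~\ref{facts}(2) to $\pi_1Y$.
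\end{proof}

\begin{remark}\label{traces}
The retraction shows that $Y$ is nonseparating and that $H^1(M_1;\Z)\to H^1(Y;\Z)$ is onto. Thus every 1-cycle $y$ in $Y$ is the intersection of $Y$ with a 2-cycle $Z_y$ in $M_1$. In a cyclic cover dual to $Y$, the part of the preimage of $Z_y$ between consecutive lifts of $Y$ is a homology between the corresponding lifts of $y$.
\end{remark}

\begin{lemma}\label{labels}
Let $W\subset M$ be a disjoint union of $\pi_1$-injective handlebodies, and let $n\ge1$. There are a finite cover $p\colon\widehat M\to M$ and a partition of $p^{-1}(W)$ into unions of components $\widehat W_1,\dots,\widehat W_n$ with the following property. For each $d\in H_1(W;\R)$ and each $k$, the transfer of $d$ to $\widehat W_k$ equals $\frac1n\,p^!d$ in $H_1(\widehat M;\R)$, where $p^!$ is the transfer to $\widehat M$.
\end{lemma}

\begin{proof}
The property passes to further covers, so we may treat one component at a time. Assume then that $W$ is connected and that $H=\pi_1W$ is nontrivial. Take $M_1=M_{G_1}$ from Corollary~\ref{subsurface}. Let $M_{G_2}$ be its $n$-fold cyclic cover dual to $Y$, and let $t\in G_1$ generate the deck group. Since $H\le G_2$, the class $d$ lifts to a class $d_2\in H_1(M_{G_2};\R)$, and $t_*d_2=d_2$ by Remark~\ref{traces}.

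Let $\widehat G\le G_2$ be normal and of finite index in $G$, and let $q\colon\widehat M\to M_{G_2}$ be the corresponding cover. The components of $p^{-1}(W)$ correspond to the double cosets $\widehat GgH$. Choose representatives $g_l$ for $G/G_1$. The sets $g_lt^kG_2$, $1\le k\le n$, partition $G$, and each is a union of such double cosets. Assign the components in $g_lt^kG_2$ to $\widehat W_k$. The transfer of $d$ to these components is $(g_lt^k)_*q^!d_2=(g_l)_*q^!d_2$, which does not depend on $k$.
\end{proof}

\begin{definition}
A \emph{book} is a 2-complex formed from oriented circles, called \emph{bindings}, and compact, connected, oriented surfaces, called \emph{pages}, by attaching each boundary circle of each page homeomorphically to a binding. A collar of such a boundary circle is a \emph{sheet}. Its \emph{sign} is the degree of the attaching map.
\end{definition}

\begin{prop}\label{book}
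There are a convex cocompact group $L\le G$ of infinite index and a book $B\subset M_L$, whose inclusion is a homotopy equivalence, such that:
\begin{enumerate}
\item $B$ has two bindings, $c$ and $c'$, and two pages, each of genus at least three;
\item the first page has three sheets at $c$, with signs $+,+,-$, and five sheets at $c'$;
\item the second page has a single sheet, at $c'$;
\item the signs of the six sheets at $c'$ alternate in their cyclic order around $c'$.
\end{enumerate}
\end{prop}

It follows from (2)--(4) that $H_2(B)=0$, with coefficients in $\Z$ or $\Z/2$, and that $c$ and $c'$ are null-homologous in $B$.

\begin{proof}
Choose a quasi-Fuchsian group $J_1=\pi_1Y_1$ and a simple closed curve $c_0$ that separates $Y_1$ into surfaces $P_1$ and $P_2$ of genus at least three. We also regard $c_0$ as an element of $J_1$. In the Kleinian manifold $Y_1\times[0,1]$, take disjoint regular neighborhoods of $c_0\times\{0\}$ and $c_0\times\{1\}$. Their $c_0$-invariant lifts $\Pi_2$ and $\Pi_3$ are topological half-spaces, meeting $\partial\HH$ in strips $U_2$ and $U_3$. Each element of $J_1\setminus\langle c_0\rangle$ moves $\Pi_2\cup\Pi_3$ off itself.

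For $i=2,3$, apply Lemma~\ref{trap} to $\langle c_0\rangle$, with $\Theta_0=\Omega(\langle c_0\rangle)\setminus\Int U_i$ and with $\Theta_1$ the core line of $U_i$. We obtain a quasi-Fuchsian group $J_i=\pi_1Y_i$ containing $c_0$. Let $\Pi_i^*$ be the closure of the complement of $\Pi_i$ in $\HH\cup\Omega(\langle c_0\rangle)$. It misses $\Lambda(J_i)$ and is compact modulo $\langle c_0\rangle$. Since $\langle c_0\rangle$ is separable, we may replace $J_i$ by a subgroup of finite index containing $c_0$ so that each element of $J_i\setminus\langle c_0\rangle$ moves $\Pi_i^*$ off itself. Then $\Pi_i^*/\langle c_0\rangle$ is a collar on an annulus in the boundary of $Y_i\times[0,1]$, and so $c_0$ is simple in $Y_i$. After passing to a double cover if necessary, it is nonseparating. Let $Q_i=Y_i|_{c_0}$.

By the Klein--Maskit combination theorem \cite[Chapter VII]{Mas}, the groups $J_1,J_2,J_3$ generate their amalgamated product $L_0$ over $\langle c_0\rangle$. The quotient manifold is obtained by gluing $Y_2\times[0,1]$ and $Y_3\times[0,1]$ to the two sides of $Y_1\times[0,1]$ along annular neighborhoods of $c_0$. It has as a spine the book $B_0=Y_1\cup_{c_0}Y_2\cup_{c_0}Y_3$, whose sheets occur in the cyclic order $P_1,Q_2,Q_2,P_2,Q_3,Q_3$. The two sheets of each $Y_i$ have opposite signs. Reversing the orientation of $Q_2$ or $Q_3$ as needed, we arrange that the six signs alternate.

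Each sheet $s$ of $B_0$ is the collar of the only boundary circle of a connected oriented surface $A_s$ immersed in $B_0$. Namely, take $P_1$, or $P_2$, or $Q_i$ with its other boundary circle capped by whichever of $P_1,P_2$ has the sign opposite to that circle. Since $A_s$ has positive genus, it has connected cyclic covers of all degrees in which the boundary lifts homeomorphically. Suppose now that we are given a finite list of sheets, with repetitions allowed, in which both signs occur. Take one such cover for each entry, and glue each positive cover to each negative cover along one boundary circle, choosing the degrees so that one circle of each cover is left free. The result is a connected immersed surface whose boundary realizes the list.

Let the second page be $P_1$. Let the first page realize the list formed by the five sheets other than $P_1$, together with three distinct sheets of signs $+,+,-$. Attach the last three to a circle $c$, and the other six to a circle $c'$. This defines $B$ and a map $B\to B_0$ that is a locally injective map of graphs of spaces. It induces a locally injective, hence injective, map of Bass--Serre trees, and so an embedding of universal covers. Thus $L=\pi_1B$ injects into $G$, and $B$ embeds in $M_L$ with the stated cyclic order. Since $B$ is an aspherical 2-complex with $H_2(B;\Z/2)=0$, the group $L$ has infinite index and is not a virtual fiber group.
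\end{proof}

\section{Sutured manifold decompositions}\label{sutured}

We use the terminology of \cite{Gab1}. In particular, $(W,\gamma)$ is \emph{taut} if $W$ is irreducible and $R(\gamma)=R_+\cup R_-$ is incompressible and norm minimizing in $H_2(W,\gamma)$. Our sutured manifolds may be disconnected. All sutures are annuli, and each component has nonempty boundary and a fundamental group with no $\Z^2$ subgroup.

\begin{definition}
Call a decomposing surface $S$ \emph{groomed} if it meets each component of $R(\gamma)$ either in arcs only or in parallel, coherently oriented, nonseparating circles.
\end{definition}

\begin{thm}[Gabai]\label{gabai}
Suppose $(W,\gamma)$ is taut.
\begin{enumerate}
\item Each $w\in H^1(W;\Z)$ is dual to a groomed surface, possibly empty, that gives a taut decomposition and crosses each suture in at most one direction \cite[Lemma 0.7]{Gab2}.
\item Some finite sequence of taut decompositions along groomed surfaces ends in a product sutured manifold \cite[Theorem 4.2]{Gab1}.
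\end{enumerate}
\end{thm}

If $(W,\gamma)\overset{S}{\rightsquigarrow}(W',\gamma')$ is such a decomposition, the two copies of $S$ are $\pi_1$-injective subsurfaces of $R(\gamma')$. Hence $S$ is incompressible, and the components of $W'$ are $\pi_1$-injective in $W$. We will also use Gabai's theorem that singular surfaces define the same norm as embedded ones \cite[Corollary 6.18]{Gab1}. It implies that $x^*(p^*a)\le x^*(a)$ for any finite cover $p$.

\begin{notation}
Let $\mathcal D$ be the group of diffeomorphisms of $I=[0,1]$ that are \emph{flat}, meaning infinitely tangent to the identity, at both ends. Let $\mathcal D_c$ be the subgroup of elements supported in the interior. The group $\mathcal D$ is perfect \cite{Se}, and each element of $\mathcal D_c$ is a product of two commutators in $\mathcal D_c$ \cite{Ts}. Foliations glued along a leaf whose holonomy is flat on both sides form a smooth foliation \cite{CC}.
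\end{notation}

\begin{definition}
A foliation of $(W,\gamma)$ is \emph{admissible} if it is tangent to $R(\gamma)$, with the given co-orientation and with flat holonomy there, meets $\gamma$ transversely in a suspension foliation, and has no torus leaf.
\end{definition}

A foliation of a closed 3-manifold with no torus leaf is taut \cite{Go}. The same Euler characteristic count shows that an admissible foliation is taut, since a dead end bounded by annuli would meet $\gamma$ in a Reeb annulus. In particular, a sutured manifold with an admissible foliation is taut \cite[Theorem 2.12]{Gab1}.

\begin{notation}
Fix a vector field along $\partial W$ that points out along $R_+$, in along $R_-$, and along the $I$-fibers of $\gamma$. Call a nowhere zero extension to $W$ \emph{standard}. The normal plane bundles of two standard fields $v,v'$ are identified over $\partial W$, so the difference of their Euler classes is an element
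$$[v]-[v']\in H^2(W,\partial W;\R)=H_1(W;\R).$$
We thus regard the classes $[v]$ as lattice points in an affine space $\mathcal A(W)$ over $H_1(W;\R)$. An admissible foliation $\F$ is transverse, after isotopy, to a standard field, whose class we denote by $[\F]$. Let $\PP(W)\subset\mathcal A(W)$ be the convex hull of these classes.

Given a decomposition $(W,\gamma)\overset{S}{\rightsquigarrow}(W',\gamma')$, the co-orientations smooth $R(\gamma)\cup S$ to a branched surface, and $W'$ is the complement of an $I$-fibered neighborhood of it \cite[Construction 4.16]{Gab3}. Extending standard fields along the fibers defines an affine map $j\colon\mathcal A(W')\to\mathcal A(W)$, whose linear part is induced by inclusion.
\end{notation}

\begin{lemma}\label{extend}
Suppose $(W,\gamma)\overset{S}{\rightsquigarrow}(W',\gamma')$ is a taut decomposition along a groomed surface, or the preimage of one under a finite covering. For each admissible foliation $\F'$ of $W'$ there is an admissible foliation $\F$ of $W$ with $[\F]=j[\F']$.
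\end{lemma}

\begin{proof}
This is the inductive step of \cite[Theorem 5.1]{Gab1}; we repeat it to cover the present hypotheses. Reglue the two copies of $S$. This foliates all of $W$ except a collar of each component $R$ of $R(\gamma)$ that meets $S$. Facing $R$, the foliated region is bounded by a staircase. Its treads are the components of $R|_{S\cap R}$ and are tangent to the foliation. Its risers are the components of $(S\cap R)\times I$ and are transverse to it. On each tread $Q$ place a layer $Q\times I$, attached along $Q\times\{0\}$ and along the risers that ascend from $Q$. The new boundary is a staircase of the same shape, and we repeat indefinitely. We foliate each layer transversely to the $I$-factor so as to match the risers to which it is attached.

If $S\cap R$ consists of arcs, use product foliations. Suppose it consists of circles. Then every tread has a descending riser. Since $R$ is not a torus, every chain of annular treads leads to a tread that meets $\partial R$ or has positive genus, and there are no other treads. An annular layer passes its holonomy to the next riser. A layer meeting $\partial R$ can place the product of its incoming holonomies on a component of $\partial R$. A layer of positive genus can absorb one commutator and pass the remainder to one descending riser. Since $\mathcal D$ is perfect, all risers have trivial holonomy after finitely many rounds, and from then on we use products.

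In either case the product layers form an end of the suspension of the homomorphism $\pi_1R\to\Z$ dual to $S\cap R$, where we let $\Z$ act by a flat contraction. Adding $R$ as a leaf gives a smooth foliation $\F$. It is transverse to the $I$-fibers of the layers, so it is a suspension on $\gamma$, and $[\F]=j[\F']$. A leaf that meets a layer has boundary or is noncompact, so there is no torus leaf.
\end{proof}

By Theorem~\ref{gabai}(2), it follows that $\PP(W)$ is nonempty when $(W,\gamma)$ is taut. We next record a relative form of Thurston's inequality.

\begin{lemma}\label{inequality}
Let $T\subset W$ be a compact oriented surface, with $\partial T\subset\partial W$, that is positively transverse to a standard field $v$. Then $\langle[\F]-[v],[T]\rangle\ge0$ for every admissible $\F$.
\end{lemma}

\begin{proof}
If $\gamma\neq\emptyset$, attach $P\times I$ along $\partial P\times I=\gamma$, where $P$ is connected and of large genus. Call the result $\overline W$. Extend $v$ along the $I$-factor, and extend $\F$ transversely to it, using the perfectness of $\mathcal D$. The extended foliation is tangent to $\partial\overline W$ and has no torus leaf.

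The curves of $T\cap\gamma$ are transverse to the $I$-fibers. Extend $T$ across a collar of $\partial P\times I$ by slanted half-disks and annuli, so as to push the inessential arcs and the circles into $P\times\partial I$. Of the essential arcs, as many ascend as descend. Join them in pairs by slanted bands over disjoint arcs of $P$. We obtain a surface positively transverse to $v$ whose boundary lies in leaves.

Let $T_0$ be a component of this surface. Write $e_v(T_0)$ and $e_\F(T_0)$ for the Euler numbers of the two plane fields on $T_0$, relative to the tangent field of $\partial T_0$. Then $e_v(T_0)=\chi(T_0)$, and we must show that
$$e_\F(T_0)-\chi(T_0)=\langle[\F]-[v],[T_0]\rangle$$
is nonnegative. Cap off the boundary curves that are inessential in $\partial\overline W$, obtaining $T_1$. Each cap raises $\chi$ by one and changes $e_\F$ by $\pm1$, so $e_\F(T_0)-\chi(T_0)\ge e_\F(T_1)-\chi(T_1)$. If $T_1$ is a sphere, then $[T_0]=0$ by Novikov's theorem. Otherwise, compress $T_1$ completely and discard spheres. No disks appear, because leaves are incompressible. Roussarie--Thurston general position and the index formula \cite[Theorem 4]{Th86}, \cite{CC} now give $|e_\F(T_1)|\le-\chi(T_1)$.
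\end{proof}

Applying the lemma to decomposing surfaces dual to a basis of $H^1(W;\Z)$ and to its negative, we see that $\PP(W)$ is bounded. It is therefore a polytope with lattice vertices.

\begin{remark}\label{weights}
Let $\mathcal B$ be a co-oriented branched surface, let $u$ be an integral second homology class of the ambient manifold (relative to the boundary, if any), and let $S$ be a decomposing surface that represents the image of $u$ in the complement of $\mathcal B$. By the exact sequence of a pair, $u$ is represented by $S$ plus a 2-chain in $\mathcal B$. In other words, $u$ is given by integer weights on the sectors of the branched surface $\mathcal B\cup S$ that satisfy the branch equations and equal $1$ on $S$. If we make all the weights positive by adding a further solution, they define a surface carried by $\mathcal B\cup S$.
\end{remark}

\begin{prop}\label{face}
Let $(W,\gamma)\overset{S}{\rightsquigarrow}(W',\gamma')$ be a taut decomposition along a groomed surface dual to $w$. If $\alpha\in\PP(W)$ minimizes $w$, then $\alpha\in j(\PP(W'))$.
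\end{prop}

\begin{proof}
If not, some $w'\in H^1(W;\Z)$ satisfies $\langle\alpha-j\beta,w'\rangle<0$ for all $\beta\in\PP(W')$. Decompose $W'$ tautly along a groomed surface $S'$ dual to the restriction of $w'$. By Lemma~\ref{extend}, some $\beta\in\PP(W')$ is such that $j\beta$ is represented by a field positively transverse to the branched surface $S\cup S'$. For large $k$, this branched surface carries a surface dual to $kw+w'$, by Remark~\ref{weights}. Lemma~\ref{inequality} and convexity give $\langle\alpha-j\beta,kw+w'\rangle\ge0$. Since $j\beta\in\PP(W)$, we also have $\langle\alpha-j\beta,w\rangle\le0$. Hence $\langle\alpha-j\beta,w'\rangle\ge0$, a contradiction.
\end{proof}

\section{A persistent branched surface}\label{persistent}

A compact leaf forces the Euler class of a taut foliation of $M$ to have norm one, whereas the Hopf invariant matters only at norm zero. Roughly speaking, we replace the compact leaf in Gabai's construction by the book $B$, smoothed so that its complement is taut. We first name the properties that the two situations share.

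\begin{definition}
A \emph{product block} of a foliation is an embedded $A\times I$, foliated by the surfaces $A\times\{t\}$, where $A$ is a $\pi_1$-injective torus with one hole.
\end{definition}

\begin{definition}\label{frame}
A \emph{frame} is a splitting $M=N\cup W$, where $(W,\gamma)$ is a taut sutured manifold with $\pi_1$-injective components, together with a nowhere zero vector field on $N$ that is standard along $\partial W$, such that:
\begin{enumerate}
\item some component of $N$ carries a quasi-Fuchsian subgroup of $G$;
\item for each finite cover $p$, every admissible foliation of $p^{-1}(W)$ extends to a taut foliation that has a product block and whose normal field on $p^{-1}(N)$ is homotopic, rel boundary, to the given field.
\end{enumerate}
Taking Euler classes defines an affine map $E\colon\mathcal A(W)\to H^2(M;\R)$. The frame \emph{spans} $a$ if $a\in E(\PP(W))$.
\end{definition}

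A frame spanning $a$ pulls back, under a finite cover $p$, to a frame spanning $p^*a$. By convexity, a frame spans $a$ provided that
\begin{equation}\label{span}
\text{for each $u\in H_2(M;\Z)$, some $\beta\in\PP(W)$ has $\langle E\beta,u\rangle\le\langle a,u\rangle$.}
\end{equation}
Note also that a sphere in $M$ is null-homologous, so it is never transverse to a nowhere zero vector field.

\begin{lemma}\label{normone}
If $x^*(a)=1$, then $a$ is the Euler class of a fibration or is spanned by a frame.
\end{lemma}

\begin{proof}
Choose an integral class $z\ne0$ with $\langle a,z\rangle=-x(z)$, and a norm minimizing representative $Z$ with no sphere or torus components. If some component of $Z$ is a virtual fiber, it is a fiber, and $z$ is a fibered class. Then $x$ is linear near $z$, and $a$ is the Euler class of the fibration \cite{Th86}. Otherwise $N=Z\times I$, foliated as a product, gives a frame.

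Given $u$, decompose $W$ tautly along a groomed surface $S$ representing the image of $u$, and choose $\beta\in j(\PP(W'))$. For large $k$, the branched surface $Z\cup S$ carries a surface $T$ in the class $kz+u$. Hence
$$\langle E\beta,kz+u\rangle=\chi(T)\le-x(kz+u)\le\langle a,kz+u\rangle.$$
Since $\langle E\beta,z\rangle=\chi(Z)=\langle a,z\rangle$, this gives \eqref{span}.
\end{proof}

We now smooth the book of Proposition~\ref{book} to a co-oriented branched surface $\mathcal B$. Each page is co-oriented by its orientation. At $c$, let the two positive sheets merge and continue as the negative sheet. At $c'$, following \cite{DR}, we insert a torus. Remove the part of $B$ inside a solid torus neighborhood of $c'$, and add the boundary of that neighborhood. The six sheets cut this torus into six annuli. Because the signs alternate, the annuli can be co-oriented alternately inward and outward, so that each sheet splits smoothly into the two annuli next to it. All six cusps then face the solid torus.

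\begin{notation}
Let $N_0$ be an $I$-fibered neighborhood of $\mathcal B$. Let $V$ be the complementary solid torus around $c'$, which has six longitudinal sutures. Then $N=N_0\cup V$ is a regular neighborhood of $B$. Its boundary contains one suture $\gamma$, coming from $c$. Let $\kappa$ be the core of $\gamma$, and let $x_0=-\chi(B)$.
\end{notation}

The surface $\partial N$ is incompressible in $N$. Indeed, each page has negative Euler characteristic and each binding has at least two sheets, so an outermost arc argument moves any compressing disk off the annuli that separate the thickened pages from the thickened bindings, and none of these pieces contains such a disk. In particular, $N$ carries a quasi-Fuchsian subgroup.

\begin{definition}\label{switch}
An annulus joining two opposite sutures cuts $V$ into two solid tori, each with four longitudinal sutures. Each of these decomposes to a product along a meridian disk, with either orientation. The two resulting admissible foliations are stacks of saddles, and their classes differ by twice the core. Take the annulus as a leaf. If the two stacks point in opposite directions, we call the foliation of $V$ \emph{neutral}; we fix one such choice. Reversing one stack or the other changes the class by $+2$ or $-2$ times the core. We call $V$, and each component of its preimage in a finite cover, a \emph{switch}, and we call these three foliations its \emph{settings}.
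\end{definition}

\begin{lemma}[Persistence]\label{persist}
Suppose $N$ embeds in a finite cover $M_1$ of $M$, and let $W=M_1\setminus\Int N$. For any finite cover $p$ of $M_1$, every admissible foliation of $p^{-1}(W\cup V)$ extends, transversely to the fibers of $p^{-1}(N_0)$, to a taut foliation with a product block.
\end{lemma}

\begin{proof}
The manifold $p^{-1}(N_0)$ is a union of products $\Sigma\times I$, where $\Sigma$ is an annulus or a finite cover of a page. Along each branch curve, two of these are attached to the lower and upper thirds of a vertical boundary annulus of a thickened page, and the middle third is a suture. Foliate the thickened annuli as products. Along a boundary circle of a page, prescribe trivial holonomy if it is attached to a lower or upper third. Otherwise, prescribe the element of $\mathcal D_c$ that is the holonomy of the suture on the middle third and the identity elsewhere.

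Each page has genus at least three. The product of its prescribed holonomies is a product of two commutators, so the prescription extends to a homomorphism $\pi_1\Sigma\to\mathcal D_c$ that is trivial on a third handle. Foliate $\Sigma\times I$ by its suspension. A closed leaf that meets $p^{-1}(N_0)$ contains a finite cover of a page, so it is not a torus.
\end{proof}

It remains to choose $M_1$ so that $W$ is taut and $E(\PP(W))$ is large. Let $X$ be the exterior of $\kappa$ in $M_1$, and let $x_X$ be its Thurston norm. The surfaces $R_+$ and $R_-$ of $(W,\gamma)$ both bound $\kappa$ and have Euler characteristic $-x_0$. Since $H_2(N)=0$, they represent the same class $\sigma$, and
$$H_2(X,\partial X;\Z)=H_2(M_1,\kappa;\Z)=H_2(M_1;\Z)\oplus\Z\sigma.$$

\begin{lemma}\label{estimate}
For each $\delta>0$, the cover $M_1$ can be chosen so that
$$n\,x_0+x_X(u)\le(1+\delta)\,x_X(n\sigma+u)$$
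for all integers $n\ge0$ and all $u\in H_2(M_1;\Z)$.
\end{lemma}

\begin{proof}
Fix a compact convex core neighborhood $C\subset M_L$ with $N\subset\Int C$, and let $C_\tau$ be its $\tau$-neighborhood, with $\tau$ large. Choose $M_1$ so that $C_\tau$ embeds in it. The implied constants below do not depend on $\tau$, $M_1$, $n$, or $u$.

Since $\kappa$ is null-homologous, $n\sigma+u$ has a norm minimizing representative $S$ whose boundary is $n$ coherently oriented longitudes. Discard spheres and tori, which are null-homologous in $M_1$. There are no disks or annuli, because $\kappa$ is nontrivial and is not conjugate to its inverse. Collapse $\partial S$ onto $\kappa$, triangulate $S$ with $O(\chi_-(S))$ triangles, and straighten them. The boundary stays in $C$, and the area becomes $O(\chi_-(S))$. Now smooth the map and the distance function to $C$. By the coarea formula, some level between $1$ and $\tau-1$ cuts $S$ along a 1-manifold of length
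$$\ell=O(\chi_-(S)/\tau).$$

Curves of this 1-manifold that are shorter than a fixed small constant bound disks in $C_\tau\setminus C$. Compress $S$ along them. The remaining curves form a family $\Gamma$ with $O(\ell)$ members. They cut $S$ into a part $S_{\rm in}$ mapped to $C_\tau$ and a part $S_{\rm out}$ mapped to the complement of $C$, and
$$\chi_-(S_{\rm in})+\chi_-(S_{\rm out})\le\chi_-(S)+O(\ell).$$

In $C_\tau$ the cycle $\Gamma$ is homologous to $n\kappa$, so it bounds a chain there. Together with $S_{\rm out}$, this chain forms a cycle in $M_1$, whose intersection number with $\kappa$ is zero. Hence $\Gamma$ is null-homologous in $C_\tau\setminus\kappa$. The nearest point retraction to $C$ does not increase length, so $\Gamma$ is homotopic in $C_\tau\setminus\kappa$ to edge loops of total length $O(\ell)$ in a fixed finite complex homotopy equivalent to $C\setminus\kappa$. It follows that $\Gamma$ bounds a singular surface $\Phi$ in $C_\tau\setminus\kappa$ with $\chi_-(\Phi)=O(\ell)$. To see this, join the loops into one word, multiply by $O(\ell)$ relators to make all exponent sums vanish, and write the result as a product of $O(\ell)$ commutators.

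Since $H_2(C_\tau)=0$, the surface $S_{\rm in}\cup\Phi$ represents $n\sigma$, and so $S_{\rm out}\cup\Phi$ represents $u$. The latter misses $\kappa$, so $\chi_-(S_{\rm out}\cup\Phi)\ge x_X(u)$. Map the former to $B$ with its boundary on $c$, make it transverse to the circles that cut the sheets off the pages, and compress along any null-homotopic preimage circles. The preimage of each page then maps properly to that page with degree $n$, so $\chi_-(S_{\rm in}\cup\Phi)\ge nx_0$. Adding the two inequalities gives $nx_0+x_X(u)\le\chi_-(S)+O(\ell)$.
\end{proof}

Because the Thurston norm takes integer values, this approximate inequality has exact consequences.

\begin{thm}\label{interior}
If $x^*(a)<1$, there is a finite cover $p\colon M_1\to M$ in which $N$, with its switch neutral, gives a frame spanning $p^*a$.
\end{thm}

\begin{proof}
Choose $\delta$ with $\delta x_0\le\frac12$ and $(1+2\delta)x^*(a)\le1$, and apply Lemma~\ref{estimate}. The case $n=1$, $u=0$ shows that $x_X(\sigma)>x_0-1$, and hence $x_X(\sigma)=x_0$. Thus $R(\gamma)$, which represents $2\sigma$, is norm minimizing in $H_2(W,\gamma)$. It is incompressible because its components have negative Euler characteristic. Also, $W$ is irreducible because $N$ is connected and does not lie in a ball. So $W$ is taut. Its components are $\pi_1$-injective because $\partial N$ is incompressible in $N$. By Lemma~\ref{persist}, we have a frame.

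Fix $u\in H_2(M_1;\Z)$, and set $g(n)=x_X(n\sigma+u)-nx_0$ for $n\ge0$. This function is convex and integer valued. By the triangle inequality, it is nonincreasing and bounded below. It therefore drops by at least one at each step until, at some $n_0$, it reaches its limit $g_\infty$. Lemma~\ref{estimate} at $n=n_0$ gives
$$g(0)-g_\infty\le\delta n_0x_0+\delta g_\infty\le\tfrac12\bigl(g(0)-g_\infty\bigr)+\delta g_\infty.$$
Since $g(0)=x_X(u)\ge x(u)$, we conclude that
\begin{equation}\label{limit}
g_\infty\ge\frac{x(u)}{1+2\delta}\ge-\langle p^*a,u\rangle.
\end{equation}

Decompose $W$ along a surface $S$, as in Theorem~\ref{gabai}(1), that represents the image of $u$. Choose $\beta\in j(\PP(W'))$ represented by a standard field. Since $u\cdot\kappa=0$, the surface $S$ meets $\gamma$ only in circles, which we take disjoint from $\kappa$. Since $u\cdot c'=0$, Remark~\ref{weights} represents $u$ by weights on $\mathcal B\cup S$. For large $k$, add $2k$ to the weights on the pages and $k$ to the weights on the six annuli. The branch equations still hold, except at $c$, where the two merging sheets bring a surplus of $2k$. Remove the surplus by ending, just short of $c$, the $k$ copies of each merging sheet that lie nearest the cusp. No part of $\partial S$ meets that side of these sheets near $c$, so they end in closed curves parallel to $\kappa$.

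We obtain a surface $T$ that is transverse to the $I$-fibers, misses $\kappa$, has no sphere or disk components, and represents $2k\sigma+u$. The same recipe with $u=0$ and $S=\emptyset$ gives a surface $T_0$ with the same boundary and with $\chi(T_0)=-2kx_0$. For each of them, $\chi$ is the Euler number of the plane field relative to the tangent field of the boundary. Hence $\chi(T)-\chi(T_0)=\langle E\beta,u\rangle$, and
$$g_\infty\le g(2k)\le-\chi(T)-2kx_0=-\langle E\beta,u\rangle.$$
Together with \eqref{limit}, this proves \eqref{span}.
\end{proof}

\section{Modifying the complement}\label{modify}

A class spanned by a frame is an average of Euler classes. We would like to realize the average by foliating different lifts of $W$ differently, but Lemma~\ref{labels} applies only to handlebodies. We therefore decompose $W$ first, keeping the given class in the image of the polytope.

\begin{lemma}\label{goodcover}
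$M$ has a fibered finite cover in which every closed, connected, orientable, incompressible surface is isotopic to the fiber or has genus greater than the first Betti number of the cover.
\end{lemma}

\begin{proof}
We may assume that $M$ fibers, with associated class $\phi\colon G\to\Z$. The cyclic covers $M_n$ dual to $\phi$ have first Betti numbers bounded by some $b$. An incompressible surface of genus at most $b$ in $M_n$ is homotopic to a pleated surface whose area is bounded above and whose injectivity radius is bounded below, independently of $n$. Its fundamental group is thus generated by loops of bounded length. The values of $\phi$ on these loops are bounded and divisible by $n$, so they vanish when $n$ is large. The surface then lifts to the infinite cyclic cover, and it is isotopic to the fiber \cite{Wa}.
\end{proof}

\begin{prop}\label{handlebodies}
Suppose $M$ itself has the property in Lemma~\ref{goodcover}, and suppose a frame $M=N\cup W$ spans a rational class $a$. Then there is a sequence of taut decompositions along groomed surfaces
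$$W=W_0\rightsquigarrow W_1\rightsquigarrow\cdots\rightsquigarrow W_r$$
such that $W_r$ is a union of handlebodies and $a\in E_r(\PP(W_r))$. Here $E_i$ is the composition of $E$ with the maps $j$.
\end{prop}

\begin{proof}
Suppose $a\in E_i(\PP(W_i))$. Cut $W_i$ along disks until its boundary is incompressible, and discard the balls. Call the remaining components the \emph{cores} of $W_i$. If there are none, we are done.

Let $K$ be a core. The components of $\partial K$ are incompressible in $M$. None is a fiber, since otherwise the quasi-Fuchsian group carried by $N$ would lie in the fiber group. The restriction $H^1(W_i;\Q)\to H^1(K;\Q)$ is onto, and the image of $H^1(K;\Q)$ in $H^1(\partial K;\Q)$ has dimension equal to the total genus of $\partial K$, which exceeds $b_1(M)$. So we can choose $w'\in H^1(W_i;\Q)$ such that, for every core $K$, the restriction of $w'$ to $\partial K$ does not extend to $M$.

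Let $\alpha$ minimize $w'$ on $\PP(W_i)\cap E_i^{-1}(a)$. The linear part of $E_i$ is dual to the restriction $H^1(M)\to H^1(W_i)$. By linear programming duality, there is $u\in H^1(M;\Q)$ such that $\alpha$ minimizes $w_i=w'+u|_{W_i}$ on all of $\PP(W_i)$. Scale $w_i$ to be integral, and decompose along a surface dual to it, as in Theorem~\ref{gabai}(1), to obtain $W_{i+1}$. By Proposition~\ref{face}, $a\in E_{i+1}(\PP(W_{i+1}))$. Note that $w_i$ vanishes on $W_{i+1}$, but not on the boundary of any core of $W_i$.

Suppose the process does not stop. Each core of $W_{i+1}$ can be isotoped in $W_i$ off the cutting disks, and so into a core of $W_i$. By K\"onig's lemma, there is, after isotopy, an infinite chain of cores with $K_{i+1}\subset\Int K_i$. Choose a component $T_i$ of $\partial K_i$ on which $w_i$ is nonzero, and co-orient it into $K_i$. Then $T_i$ is not homotopic in $K_i$ into $K_{i+1}$. In particular, $K_i$ is not a product $T_i\times I$, since closed incompressible surfaces in a product are parallel to its ends \cite{Wa}.

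By Haken finiteness, three of the disjoint surfaces $T_i$ are mutually parallel in $M$, and two of these are coherently co-oriented. Label these two $T_i$ and $T_k$ so that $T_i$ points into the product region between them. If a component of $\partial K_i$ lay in the interior of this region, $K_i$ would be a product. So the region is contained in $K_i$. Thus $T_k\subset K_i$, which forces $k>i$, and $T_i$ is homotopic in $K_i$ to $T_k\subset K_{i+1}$. This is a contradiction.
\end{proof}

\begin{prop}\label{euler}
Let $a\in H^2(M;\Q)$ satisfy $x^*(a)\le1$. Some finite cover $p\colon\widehat M\to M$ has a taut foliation $\F$ with a product block and with real Euler class $p^*a$. If $x^*(a)<1$, then $\F$ can be taken to be a foliation given by Lemma~\ref{persist}, with all switches neutral.
\end{prop}

\begin{proof}
A fibration has a product block. So, by Lemma~\ref{normone} and Theorem~\ref{interior}, we may replace $M$ by a finite cover and assume that a frame spans $a$. Pass to the cover in Lemma~\ref{goodcover}, and apply Proposition~\ref{handlebodies}. Since $a$ is rational, there are admissible foliations $\F_1,\dots,\F_n$ of $W_r$, not necessarily distinct, with $a=\frac1n\sum_kE_r[\F_k]$.

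Apply Lemma~\ref{labels} to $W_r$, and foliate $\widehat W_k$ by the pullback of $\F_k$. By Lemma~\ref{extend} and Definition~\ref{frame}, this yields a taut foliation $\F$ of $\widehat M$. Put $d_k=[\F_k]-[\F_1]\in H_1(W_r;\R)$. Then $e(\F)-p^*E_r[\F_1]$ is Poincar\'e dual to the sum over $k$ of the transfers of $d_k$ to $\widehat W_k$, which is $\frac1n\sum_kp^!d_k$. Hence $e(\F)=p^*a$.
\end{proof}

\section{Application to plane fields and Haefliger structures}\label{application}

We recall Pontryagin's classification of plane fields; see \cite[Section 4]{Gom}. Two plane fields have a primary difference class in $H^2(M;\Z)$, whose double is the difference of their Euler classes. If it vanishes, one is obtained from the other, up to homotopy, by inserting an element $d\in\pi_3(S^2)=\Z$ in a ball. They are then homotopic exactly when $d$ lies in the image of $e\colon H_2(M;\Z)\to\Z$. Under a cover of degree $n$, the integer $d$ becomes $nd$.

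If $TM$ is trivialized, a plane field is a map to $S^2$, and the preimage of a regular value is a framed link. The primary difference from the constant map is dual to this link. When the link is null-homologous, $d$ is its self-linking number, the \emph{Hopf invariant}.

\begin{prop}\label{hopf}
Suppose $M$ has a foliation $\F$ given by Lemma~\ref{persist}, with all switches neutral, and suppose $TM$ is trivialized so that the normal field of $\F$ is constant. For every $d\in\Z$ there is a finite cover, of some degree $n$, with a taut foliation that has a product block, a null-homologous Pontryagin link, and Hopf invariant $nd$.
\end{prop}

\begin{proof}
Let $g\in G$ represent the core of a switch. If $g'$ is a conjugate of $g$ whose axis is far enough from that of $g$, then $H=\langle g,g'\rangle$ is free of rank two. Apply Corollary~\ref{subsurface} with $P$ a torus with one hole. Replace $M$ by the resulting cover, and multiply $d$ by its degree. Now $M$ retracts onto $Y$, and it contains switches whose cores are homotopic to loops $a$ and $b$ in $Y$. These loops form a basis of $H_1(P)$, so $a\cdot b=\pm1$. In particular, they are independent in $H_1(M)$, and the two switches are distinct.

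Let $M_\infty$ be the infinite cyclic cover dual to $Y$, and let $Y_i$, $i\in\Z$, be the successive lifts of $Y$. For each $i$, there are lifts of the two switches whose cores are homotopic to the copies of $a$ and $b$ in $Y_i$. Changing the setting of one of these changes the constant map only inside that switch. By Definition~\ref{switch}, the resulting framed link is homologous in the switch to the core, with whichever orientation we choose. Fix $m\ge1$, and let $s_1,\dots,s_{4m}$ be the sequence
$$\underbrace{a,\dots,a}_m,\ \underbrace{b,\dots,b}_m,\ \underbrace{-a,\dots,-a}_m,\ \underbrace{-b,\dots,-b}_m.$$
For each $i$, reset one switch so as to produce a framed link $\lambda_i$ homologous to the copy $y_i$ of $s_i$ in $Y_i$. We use only four models, up to deck translation. Let $\lambda=\bigcup\lambda_i$, and let $\lambda'$ be its framing push-off. Let $y=\sum y_i$, and let $y'$ be obtained by pushing each $y_i$ slightly toward $Y_{i+1}$.

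Put $r_i=s_1+\dots+s_i$, so that $r_{4m}=0$. Choose $Z_a$ and $Z_b$ as in Remark~\ref{traces}, and define $Z_{r_i}$ by linearity. Let $D_i$ be the part of the preimage of $Z_{r_i}$ between $Y_i$ and $Y_{i+1}$, oriented so that its boundary is $r_i$ in $Y_i$ minus $r_i$ in $Y_{i+1}$. Then $D=\sum D_i$ has boundary $y$, and, for a sign $\epsilon$ that depends only on conventions,
$$D\cdot y'=\epsilon\sum_i r_i\cdot s_i=2\epsilon\,m^2\,(a\cdot b).$$

Choose 2-chains $C_i$ and $C_i'$ with boundaries $\lambda_i-y_i$ and $\lambda_i'-y_i'$, in general position and again from four models up to translation. Each meets a bounded number of our curves, in a bounded number of points. The link $\lambda$ bounds $D+\sum C_i$, and its self-linking number is
$$h=\Bigl(D+\sum C_i\Bigr)\cdot\lambda'=D\cdot y'\pm y\cdot\sum C_i'+\sum C_i\cdot\lambda'=2\epsilon\,m^2\,(a\cdot b)+O(m).$$
All of these chains lie in a run of $\ell=4m+O(1)$ consecutive fundamental domains of $M_\infty$. Interchanging $a$ and $b$ reverses the sign of the leading term. So, if $d\neq0$, we can arrange that $h$ has the sign of $d$ and that $|h|\ge\ell\,|d|$.

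Take the cyclic cover of degree $n=|h|$ dual to $Y$. It contains $|d|$ disjoint runs of length $\ell$. Reset the switches in each run as above, and use Lemma~\ref{persist} to obtain a taut foliation. The links in different runs bound disjoint chains, so the Hopf invariant is $|d|\,h=nd$.
\end{proof}

The classifying space $B\overline\Gamma_1$ of Haefliger structures is 2-connected \cite{Ma,Th74}. A Haefliger structure $\mathcal H$ on $M$ is therefore determined, up to homotopy, by the image $\eta(\mathcal H)\in H_3(B\overline\Gamma_1;\Z)$ of the fundamental class. By Mather's theorem \cite{Ma}, the map $H_2(\mathcal D_c;\Z)\to H_3(B\overline\Gamma_1;\Z)$, which sends a representation of a closed surface group to the class of its suspension, is an isomorphism. Here $\mathcal D_c$ has the discrete topology.

\begin{thm}\label{main}
Let $M$ be a closed hyperbolic 3-manifold. A pair $(\xi,\mathcal H)$ on $M$ is virtually taut if and only if $x^*(e(\xi))\le1$.
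\end{thm}

\begin{proof}
Necessity follows from Thurston's inequality, applied in the cover to the preimages of norm minimizing surfaces.

For the converse we pass to a succession of finite covers, keeping the same names for pulled back objects. By Proposition~\ref{euler}, we may assume that $M$ has a taut foliation $\F$, with a product block, whose real Euler class is that of $\xi$. The primary difference between $T\F$ and $\xi$ is then a torsion class. A torsion class in $H^2(M;\Z)$ is the Bockstein of a class in $H^1(M;\Z/k)$, so it vanishes in a finite cover. Thus we may assume that $\xi$ differs from $T\F$ by an integer $d$.

Suppose $e(\xi)$ is not torsion. Choose a connected surface $Z$ with $k=\langle e(\xi),Z\rangle\ne0$, and pass to the cyclic cover of degree $|k|$ dual to $Z$. The surface $Z$ lifts, and the difference becomes $|k|d$, so the two plane fields become homotopic.

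Suppose $e(\xi)$ is torsion. Then $x^*(e(\xi))=0$, so $\F$ is given by Lemma~\ref{persist} with neutral switches. After a further cover, $e(\F)=0$ integrally, and we can trivialize $TM$ so that the normal field of $\F$ is constant. Proposition~\ref{hopf} now provides a cover with a taut foliation homotopic to $\xi$.

In either case we may assume that $T\F$ is homotopic to $\xi$ and that $\F$ has a product block $A\times I$. Represent $\eta(\mathcal H)-\eta(\F)$ by a homomorphism $\rho$ from a closed surface group of genus $g\ge2$ to $\mathcal D_c$. By separability, there is a finite cover, of some degree $n$, in which a component $\widehat A$ of the preimage of $A$ has genus at least $g$. In this cover the discrepancy is $n$ times the class of $\rho$. Let $\rho_n$ act by a copy of $\rho$ on each of $n$ consecutive subintervals of $I$. Refoliate $\widehat A\times I$ as the suspension whose holonomy is $\rho_n$ on $g$ handles and is trivial on the rest of $\widehat A$.

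This leaves the foliation unchanged near the boundary of $\widehat A\times I$, and it adds $n$ times the class of $\rho$ to $\eta$. The new foliation is transverse to the $I$-factor, so its plane field is still homotopic to $\xi$. A closed leaf that meets $\widehat A\times I$ has genus at least two, so the foliation is still taut.
\end{proof}

\begin{cor}\label{final}
Let $M$ be a closed hyperbolic 3-manifold.
\begin{enumerate}
\item Given a trivialization of $TM$, an integer $d$, and a real number $t$, there is a finite cover, of some degree $n$, with a taut foliation that has Euler class zero, Hopf invariant $nd$, and Godbillon--Vey number $nt$.
\item A plane field $\xi$ on $M$ is virtually homotopic to a tight contact structure if and only if $x^*(e(\xi))\le1$. The contact structure can be chosen universally tight and of either sign.
\end{enumerate}
\end{cor}

\begin{proof}
The Godbillon--Vey homomorphism $H_3(B\overline\Gamma_1;\Z)\to\R$ is onto \cite{Th72}, so (1) is a special case of Theorem~\ref{main}. For (2), a taut foliation of a hyperbolic manifold is approximated by universally tight contact structures of both signs, and tight contact structures satisfy Thurston's inequality \cite{ET}.
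\end{proof}

\begin{thebibliography}{99}

\bibitem{Ag1} I. Agol, \emph{Tameness of hyperbolic 3-manifolds}, arXiv:math/0405568.

\bibitem{Ag2} I. Agol, \emph{The virtual Haken conjecture}, with an appendix by I. Agol, D. Groves, and J. Manning, Doc. Math. \textbf{18} (2013).

\bibitem{AZ} I. Agol and Y. Zhang, \emph{Guts in sutured decompositions and the Thurston norm}, arXiv:2203.12095.

\bibitem{CG} D. Calegari and D. Gabai, \emph{Shrinkwrapping and the taming of hyperbolic 3-manifolds}, J. Amer. Math. Soc. \textbf{19} (2006).

\bibitem{Ca} R. Canary, \emph{A covering theorem for hyperbolic 3-manifolds and its applications}, Topology \textbf{35} (1996).

\bibitem{CC} A. Candel and L. Conlon, \emph{Foliations I, II}, Amer. Math. Soc., 2000 and 2003.

\bibitem{CF} D. Cooper and D. Futer, \emph{Ubiquitous quasi-Fuchsian surfaces in cusped hyperbolic 3-manifolds}, Geom. Topol. \textbf{23} (2019).

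\bibitem{DR} C. Delman and R. Roberts, \emph{Taut foliations from double-diamond replacements}, arXiv:1907.01899.

\bibitem{ET} Y. Eliashberg and W. Thurston, \emph{Confoliations}, Amer. Math. Soc., 1998.

\bibitem{Gab1} D. Gabai, \emph{Foliations and the topology of 3-manifolds}, J. Differential Geom. \textbf{18} (1983).

\bibitem{Gab2} D. Gabai, \emph{Foliations and the topology of 3-manifolds II}, J. Differential Geom. \textbf{26} (1987).

\bibitem{Gab3} D. Gabai, \emph{Foliations and the topology of 3-manifolds III}, J. Differential Geom. \textbf{26} (1987).

\bibitem{GY} D. Gabai and M. Yazdi, \emph{The fully marked surface theorem}, Acta Math. \textbf{225} (2020).

\bibitem{Gom} R. Gompf, \emph{Handlebody construction of Stein surfaces}, Ann. of Math. \textbf{148} (1998).

\bibitem{Go} S. Goodman, \emph{Closed leaves in foliations of codimension one}, Comment. Math. Helv. \textbf{50} (1975).

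\bibitem{HW} F. Haglund and D. Wise, \emph{Special cube complexes}, Geom. Funct. Anal. \textbf{17} (2008).

\bibitem{Ju} A. Juh\'asz, \emph{The sutured Floer homology polytope}, Geom. Topol. \textbf{14} (2010).

\bibitem{KaM} J. Kahn and V. Markovic, \emph{Immersing almost geodesic surfaces in a closed hyperbolic three manifold}, Ann. of Math. \textbf{175} (2012).

\bibitem{KrM} P. Kronheimer and T. Mrowka, \emph{Monopoles and contact structures}, Invent. Math. \textbf{130} (1997).

\bibitem{Liu1} Y. Liu, \emph{On the Euler class one conjecture for fillable contact structures}, arXiv:2409.14504.

\bibitem{Liu2} Y. Liu, \emph{A criterion for virtual Euler class one}, arXiv:2411.11492.

\bibitem{Mas} B. Maskit, \emph{Kleinian groups}, Springer, 1988.

\bibitem{Ma} J. Mather, \emph{Integrability in codimension 1}, Comment. Math. Helv. \textbf{48} (1973).

\bibitem{Mi} A. Minasyan, \emph{Separable subsets of GFERF negatively curved groups}, J. Algebra \textbf{304} (2006).

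\bibitem{Sc} P. Scott, \emph{Subgroups of surface groups are almost geometric}, J. London Math. Soc. \textbf{17} (1978).

\bibitem{Se} F. Sergeraert, \emph{Feuilletages et diff\'eomorphismes infiniment tangents \`a l'identit\'e}, Invent. Math. \textbf{39} (1977).

\bibitem{Sun} H. Sun, \emph{Virtual homological torsion of closed hyperbolic 3-manifolds}, J. Differential Geom. \textbf{100} (2015).

\bibitem{SS} P. Susskind and G. Swarup, \emph{Limit sets of geometrically finite hyperbolic groups}, Amer. J. Math. \textbf{114} (1992).

\bibitem{Th72} W. Thurston, \emph{Noncobordant foliations of $S^3$}, Bull. Amer. Math. Soc. \textbf{78} (1972).

\bibitem{Th74} W. Thurston, \emph{Foliations and groups of diffeomorphisms}, Bull. Amer. Math. Soc. \textbf{80} (1974).

\bibitem{Th76} W. Thurston, \emph{Existence of codimension-one foliations}, Ann. of Math. \textbf{104} (1976).

\bibitem{Th86} W. Thurston, \emph{A norm for the homology of 3-manifolds}, Mem. Amer. Math. Soc. \textbf{59} (1986), no. 339.

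\bibitem{Ts} T. Tsuboi, \emph{On the uniform perfectness of diffeomorphism groups}, Adv. Stud. Pure Math. \textbf{52} (2008).

\bibitem{Wa} F. Waldhausen, \emph{On irreducible 3-manifolds which are sufficiently large}, Ann. of Math. \textbf{87} (1968).

\bibitem{Xie} Y. Xie, \emph{The Euler classes of taut foliations on graph manifolds}, arXiv:2609.39875.

\bibitem{Ya} M. Yazdi, \emph{On Thurston's Euler class-one conjecture}, Acta Math. \textbf{225} (2020).

\end{thebibliography}

\end{document}
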